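\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathbb U}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
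\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\acl}{acl}

\begin{document}

\title{Categoricity and the Schwarzian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all rational functions $R$ for which the equation $S(y)+R(y)(y')^2=0$ defines, as Freitag and Scanlon showed that the equation of the $j$-function does, a strongly minimal set with trivial forking geometry which is not $\aleph_0$-categorical. These equations are exactly the pullbacks, by rational functions, of the uniformizing equations of arithmetic Fuchsian groups. Nothing is assumed about the singularities or the monodromy. The result follows from an arithmeticity theorem for meromorphic projective connections, on curves of any genus, which are preserved by infinitely many possibly ramified correspondences. We then prove effective finiteness results. For every other strongly minimal equation of this form, at most $\frac{78}{7}\deg R$ solutions are algebraic over a given one. The non-$\aleph_0$-categorical strongly minimal equations of bounded degree form a constructible set, and only finitely many of them are hypergeometric.
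\end{abstract}

\maketitle

\section{Introduction}

The trichotomy theorem of Hrushovski and Sokolovi\'c~\cite{HrSo} classifies the strongly minimal sets in differentially closed fields of characteristic zero, except for those with trivial forking geometry. For a long time it seemed possible that all of the trivial ones are $\aleph_0$-categorical, so that a generic solution of such an equation would be interalgebraic with only finitely many others. Freitag and Scanlon~\cite{FS} showed that this is false. The order three equation of the $j$-function is strongly minimal and trivial, while the Hecke correspondences make infinitely many solutions algebraic over any one. Their example raises the converse problem of deciding whether such behavior must have an arithmetic source.

The equation of $j$ belongs to the family of \emph{Schwarzian equations}
\begin{equation}\label{star}
\chi_R(y):=S(y)+R(y)(y')^2=0,\qquad S(y)=\Bigl(\frac{y''}{y'}\Bigr)'-\frac12\Bigl(\frac{y''}{y'}\Bigr)^2,
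\end{equation}
where $R\in\CC(y)$. Casale, Freitag and Nagloo~\cite{CFN} proved that \eqref{star} is strongly minimal and trivial whenever an associated Riccati equation has no algebraic solution. When $R=R_\Gamma$ comes from the uniformization of a genus zero lattice $\Gamma\le\PSL_2(\RR)$, they deduced from Margulis's commensurator theorem~\cite{Margulis} that $\aleph_0$-categoricity fails just in case $\Gamma$ is arithmetic, and they asked whether there are examples which do not arise from arithmetic Fuchsian groups. With Bl\'azquez-Sanz, they extended this analysis to lattices of any genus~\cite{BCFN2} and treated the hypergeometric equations with algebraically independent parameters~\cite{BCFN1}. Equations attached to Shimura varieties of higher dimension are studied in~\cite{BCFN2,PS}. Uniformizing equations are very special among the equations \eqref{star}, however. In general the singularities may be irregular or apparent and the monodromy need not be discrete. To our knowledge, no criterion for $\aleph_0$-categoricity was known in this generality, even for hypergeometric equations.

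We solve the problem for all $R$. Our main result, Theorem~\ref{main}, is that a strongly minimal equation \eqref{star} fails to be $\aleph_0$-categorical if and only if
$$\chi_R(y)=\chi_{R_\Gamma}(f(y))$$
for some arithmetic Fuchsian group $\Gamma$ of genus zero and some nonconstant $f\in\CC(y)$. The same criterion holds for every fiber $\chi_R(y)=a$. Thus, among Schwarzian equations, the question of Casale, Freitag and Nagloo has a negative answer. We make no claim about equations of other forms. The criterion cannot be read from the monodromy alone: in Example~\ref{modularmono} the monodromy group is $\PSL_2(\ZZ)$, and yet distinct solutions are always independent.

The classification has a quantitative form. If \eqref{star} is strongly minimal and is not such a pullback, then at most $\frac{78}{7}\deg R$ solutions are algebraic over a given one. We derive this from a sharp inequality of Hurwitz type, Theorem~\ref{bound}. We also show that the non-$\aleph_0$-categorical strongly minimal equations of bounded degree form a constructible set, and that among the hypergeometric equations with arbitrary complex exponents there are only finitely many.

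These results rest on a geometric statement, Theorem~\ref{arith}: a non-Liouvillian meromorphic projective connection on a curve which is preserved by infinitely many correspondences is pulled back from a Shimura curve. For uniformizing connections this is Margulis's theorem for $\PSL_2(\RR)$, which Mochizuki~\cite{Mochizuki} expressed in terms of \'etale correspondences. Our correspondences may be ramified, and at the outset there is no lattice to which that theorem could be applied. We do not use it. Instead we observe that the correspondences cannot preserve a nonzero quadratic differential, and we construct such a differential from each way in which arithmeticity might fail. A flat metric with conical points excludes bad singularities, the Narasimhan--Seshadri theorem controls the Galois conjugates of the monodromy, and minimizing energy over maps to a tree shows that its traces are integral.

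Several of these ideas have precedents. Invariant pluricanonical forms were studied for \'etale correspondences by Krishnamoorthy~\cite{Kri}. The plan of proving arithmeticity one place at a time, with Higgs fields at the infinite places and trees at the finite ones, comes from the work of Simpson~\cite{Simpson}, Gromov and Schoen~\cite{GS}, and Corlette and Simpson~\cite{CS} on rigid local systems. Here invariance under correspondences takes over the role of rigidity. The final passage from traces to a quaternion order follows Takeuchi~\cite{Tak75}.

Section~\ref{basic} collects what we need about projective connections. In Section~\ref{invsect} we study invariants of correspondences and constrain the singularities. Section~\ref{treesect} attaches a quadratic differential to an action on a tree. The arithmeticity theorem is proved in Section~\ref{monosect} and is applied to differential fields in Section~\ref{catsect}. The last section contains the effective results.

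\section{Basic theory of projective connections}\label{basic}

A \emph{curve} is a smooth connected projective curve over $\CC$, and a \emph{map} of curves is a nonconstant morphism. We write $g_X$ for the genus of $X$, $K_X$ for its canonical bundle, $\fh$ for the upper half-plane, and $S_x$ for the Schwarzian with respect to $d/dx$. The chain rule reads
$$S_x(\tau)=S_z(\tau)\,(dz/dx)^2+S_x(z).$$

A \emph{projective connection} $P$ on $X$ assigns to each nonconstant $x\in\CC(X)$ a function $P_x\in\CC(X)$ in such a way that
\begin{equation}\label{rule}
P_x=P_z\,(dz/dx)^2+S_x(z).
\end{equation}
One $P_x$ may be chosen freely, and it determines the others. The same rule defines $P_z$ for a local analytic coordinate $z$, and defines the pullback $f^*P$ under a map $f:Y\to X$. The difference of two projective connections is a rational quadratic differential. We identify $R\in\CC(y)$ with the connection on $\PP^1$ for which $P_y=R$.

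A \emph{developing map} of $P$ is a local solution $\tau$ of $S_x(\tau)=P_x$. It is unique up to the action of $\PSL_2(\CC)$, and is a ratio of two solutions of
\begin{equation}\label{linear}
\psi_{xx}+\tfrac12P_x\,\psi=0.
\end{equation}
We call $P$ \emph{Liouvillian} if $P_x=dA/dx-A^2/2$ for some $A$ algebraic over $\CC(x)$. Equivalently, $\tau_{xx}/\tau_x$ is algebraic for some developing map. This does not depend on $x$, and $f^*P$ is Liouvillian if and only if $P$ is. If $P$ is not Liouvillian, then the differential Galois group of \eqref{linear} is $\SL_2(\CC)$~\cite{Kovacic}. If in addition all singularities are regular, then the monodromy group is Zariski dense in $\SL_2(\CC)$, by Schlesinger's theorem~\cite[Chapter 5]{vdPS}.

Let $z$ be a local coordinate at $p\in X$ and let $m(p)$ be the order of the pole of $P_z$. The point $p$ is \emph{irregular} if $m(p)\ge3$. Otherwise it is \emph{regular}, and
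$$P_z=\frac{1-\theta(p)^2}{2z^2}+O(1/z)$$
for a complex number $\theta(p)$ defined up to sign. The exponents of \eqref{linear} in the coordinate $z$ are then $(1\pm\theta(p))/2$. Suppose that $f:Y\to X$ has ramification index $e$ at a point $\tilde p$ above $p$. By \eqref{rule}, $\tilde p$ is regular for $f^*P$ if and only if $p$ is regular for $P$, and
\begin{equation}\label{local}
\theta(\tilde p)=\pm e\,\theta(p)\quad\text{or}\quad m(\tilde p)-2=e\,(m(p)-2)
\end{equation}
in the regular and the irregular case respectively.

For a lattice $\Gamma\le\PSL_2(\RR)$, let $X_\Gamma$ be the compactification of $\Gamma\backslash\fh$, and let $P_\Gamma$ be the connection whose developing map is inverse to $\fh\to X_\Gamma$. In genus zero, a choice of coordinate on $X_\Gamma$ turns $P_\Gamma$ into a rational function $R_\Gamma$. Recall that $\Gamma$ is \emph{arithmetic} if, up to conjugation, it is commensurable with the image of the norm one group of an order in a quaternion algebra, over a totally real number field, which is split at exactly one infinite place.

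\begin{defn}
A projective connection $P$ on $X$ is \emph{arithmetic} if $P=f^*P_\Gamma$ for some arithmetic lattice $\Gamma$ and some map $f:X\to X_\Gamma$.
\end{defn}

Fix an algebraic closure $\Omega$ of $\CC(X)$. The rule \eqref{rule} defines $P_x\in\Omega$ for every nonconstant $x\in\Omega$. Put
$$G=\{\sigma\in\Aut(\Omega/\CC): P_{\sigma x}=\sigma(P_x)\text{ for all nonconstant }x\}.$$
It suffices to check the condition for one $x$, so $G$ contains $\Gal(\Omega/\CC(X))$. We define
$$N(X,P)=[G:\Gal(\Omega/\CC(X))].$$
For $R\in\CC(y)$, the index $N(R):=N(\PP^1,R)$ is the number of nonconstant $z\in\CC(y)^{\rm alg}$ with
\begin{equation}\label{selfcorr}
S_y(z)+R(z)(dz/dy)^2=R(y).
\end{equation}

\begin{lem}\label{index}
\begin{enumerate}
\item For any map $f:Y\to X$ we have $N(Y,f^*P)=\deg f\cdot N(X,P)$.
\item If $N(X,P)$ is finite, then $P=f^*P_0$ for some map $f:X\to X_0$ of degree $N(X,P)$ and some projective connection $P_0$ on $X_0$.
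\item If $P$ is arithmetic, then $P$ is not Liouvillian and $N(X,P)$ is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the two connections have the same group $G$.

For (2), every element of $\CC(X)$ has finite $G$-orbit, so $\CC(X)$ is a finite extension of the fixed field $\Omega^G=:\CC(X_0)$. The group $G$ is dense in $\Gal(\Omega/\CC(X_0))$ and contains an open subgroup, so the two groups are equal. This gives the degree. For nonconstant $x\in\CC(X_0)$ the function $P_x$ is fixed by $G$, so $P$ descends to $X_0$.

For (3) we may assume that $P=P_\Gamma$. The monodromy group of a Liouvillian connection has a subgroup of finite index acting by affine maps, which a lattice does not. For $\gamma$ in the commensurator of $\Gamma$, the substitution $\tau\mapsto\gamma\tau$ embeds $\CC(X_\Gamma)$ in its algebraic closure and preserves $P_\Gamma$. Distinct cosets $\Gamma\gamma$ give distinct embeddings, and there are infinitely many cosets because $\Gamma$ is arithmetic.
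\end{proof}

\section{Invariants of correspondences}\label{invsect}

Throughout this section \emph{$P$ is not Liouvillian and $N(X,P)$ is infinite}.

A \emph{correspondence} is a curve $Z$ with maps $f_1,f_2:Z\to X$ such that $f_1^*P=f_2^*P$. Each $\sigma\in G$ gives one, with function field $\CC(X)\,\sigma(\CC(X))$. An object on $X$ is \emph{invariant} if its two pullbacks agree for every correspondence. In checking this we may replace $Z$ by any cover.

\begin{lem}\label{noinv}
Every invariant rational function is constant, every invariant rational quadratic differential is zero, and $P$ is the only invariant projective connection.
\end{lem}

\begin{proof}
An invariant function $h$ is fixed by $G$. If it were nonconstant, we would have $N(X,P)\le[\CC(X):\CC(h)]$.

Suppose that $\phi\ne0$ is an invariant quadratic differential, and write $\phi=(du)^2$ locally. Then $A=u_{xx}/u_x$ is rational, and $Q_x=S_x(u)$ defines a projective connection whose formation commutes with pullback. Hence $(P-Q)/\phi$ is an invariant function, and so is a constant $-\lambda^2/2$. This says that $P_u=-\lambda^2/2$. Thus $\tau=e^{\lambda u}$, or $\tau=u$ if $\lambda=0$, is a developing map of $P$. But then $\tau_{xx}/\tau_x=A+\lambda u_x$ is algebraic, contrary to our hypothesis.

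The last assertion follows by taking differences.
\end{proof}

An \emph{angle function} is a function $w:X\to\RR$ which equals $1$ outside a finite set. Its pullback is given by $(f^*w)(\tilde p)=e\,w(f(\tilde p))$, where $e$ is the ramification index at $\tilde p$. Put
$$\kappa(w)=2g_X-2+\sum_{p\in X}(1-w(p)).$$
The Riemann--Hurwitz formula gives $\kappa(f^*w)=\deg f\cdot\kappa(w)$.

We use the following theorem of Picard and Heins~\cite{Heins}. If $w\ge0$ and $\kappa(w)>0$, then there is a unique conformal metric of curvature $-1$ on $\{p:w(p)=1\}$ whose density near each $p\in X$ is comparable to $|z|^{w(p)-1}$ if $w(p)>0$, and to $1/(|z|\log(1/|z|))$ if $w(p)=0$.

\begin{lem}\label{angles}
Let $w$ be an invariant angle function.
\begin{enumerate}
\item We have $\kappa(w)\neq0$.
\item If $w\ge0$ and $\kappa(w)>0$, then over some Zariski open set $P$ has a developing map with monodromy in $\PSL_2(\RR)$, all of whose continuations take values in $\fh$.
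\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\kappa(w)=0$ and fix a nonconstant $x\in\CC(X)$. The real numbers $c_p=w(p)-1-\ord_p(dx)$ have sum zero. So there is a real function $h$ such that $h-c_p\log|z|$ is harmonic near each $p$, namely the real part of the integral of the differential of the third kind with residues $c_p$ and imaginary periods. The metric $e^h|dx|$ is flat, and near $p$ its density is $|z|^{w(p)-1}$ times the exponential of a harmonic function. By the maximum principle, these conditions determine a metric up to a constant factor. The function $A=2\,\partial h/\partial x$ is rational, and it equals $u_{xx}/u_x$ for any holomorphic local isometry $u$ to $\CC$. Hence $Q_x=S_x(u)=dA/dx-A^2/2$ is a Liouvillian projective connection. On a correspondence, the two pullbacks of the metric have the same angle function and are therefore proportional. So $Q$ is invariant, and $Q=P$ by Lemma~\ref{noinv}. This is a contradiction.

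For (2), take the metric of Picard and Heins and a holomorphic local isometry $\tau$ to $\fh$. It continues along every path in $\{p:w(p)=1\}$, with monodromy in $\PSL_2(\RR)$. Near a remaining point, the Schwarz lemma shows that the local monodromy is not hyperbolic. By the removable singularity theorem, $\tau$ is then a M\"obius transform of a power or of the logarithm of a local coordinate. So $Q_x=S_x(\tau)$ is rational. Uniqueness of the metric on each correspondence shows that $Q$ is invariant, and again $Q=P$.
\end{proof}

\begin{prop}\label{regular}
Every point $p\in X$ is regular, with $\theta(p)\in\QQ$.
\end{prop}

\begin{proof}
For $\lambda\in\RR$ define an angle function by
$$w_\lambda(p)=\begin{cases}|\theta(p)|&\text{if $p$ is regular and }\theta(p)\in\QQ,\\ \lambda\,|\theta(p)|&\text{if $p$ is regular and }\theta(p)\notin\QQ,\\ \lambda\,(m(p)-2)&\text{if $p$ is irregular.}\end{cases}$$
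By \eqref{local}, $f^*w_\lambda$ is obtained from $f^*P$ by the same recipe. Hence $w_\lambda$ is invariant. If the second or third case occurs, then $\kappa(w_\lambda)$ is a nonconstant affine function of $\lambda$. It then vanishes for some $\lambda$, contradicting Lemma~\ref{angles}(1).
\end{proof}

\section{Trees and quadratic differentials}\label{treesect}

The differential constructed in this section is essentially the Hopf differential of a harmonic map to a tree~\cite{GS,CS}, and the convexity argument is that of Korevaar and Schoen~\cite{KS}. We need compatibility with ramified pullback, but we do not need the harmonic map itself, so we give a direct proof.

Let $T$ be a locally finite simplicial tree with edges of length one. Let $X^\circ$ be the complement of a finite set in a curve $X$, and let $\pi_1(X^\circ)$ act on $T$ so that the loop around each puncture fixes a point. Write $\cT$ for the associated flat bundle over $X^\circ$ with fiber $T$.

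\begin{prop}\label{tree}
To each such $\cT$ one can attach a rational quadratic differential $\phi(\cT)$ on $X$ with the following properties.
\begin{enumerate}
\item It depends only on the isomorphism class of $\cT$, and is unchanged when finitely many points are removed from $X^\circ$.
\item For every map $f:Z\to X$ we have $\phi(f^*\cT)=f^*\phi(\cT)$.
\item If some element of $\pi_1(X^\circ)$ has positive translation length on $T$, then $\phi(\cT)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider locally Lipschitz sections $u$ of $\cT$ defined outside a finite set, which may depend on $u$. Locally $u$ is a map from a plane domain to $T$. Over an open edge it is a real Lipschitz function, so it is differentiable almost everywhere. For a vertex $v$, the function $d(u(\cdot),v)$ has derivative zero almost everywhere on $u^{-1}(v)$. Thus $u$ has almost everywhere a real differential $du$, defined up to sign, which measures its infinitesimal stretching. Put
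$$\phi(u)=u_z^2\,dz^2,\qquad E(u)=2\int_X|\phi(u)|,$$
and call $u$ \emph{admissible} if $E(u)<\infty$.

Fix a smooth conformal metric on $X$. Give the unit tangent bundle the measure which is area on the base and has mass one on each circle, and let $D_u(\xi)=|du(\xi)|$. From
$$du(\xi)^2=2|u_z|^2|\xi|^2+2\operatorname{Re}(u_z^2\xi^2)$$
we see that $E(u)=\|D_u\|_2^2$ and that $\phi(u)$ is a Fourier coefficient of $D_u^2$ along the circles. In particular,
\begin{equation}\label{fourier}
\|\phi(u)-\phi(v)\|_1\le\|D_u^2-D_v^2\|_1\le\|D_u-D_v\|_2\,\|D_u+D_v\|_2.
\end{equation}

A finitely supported probability measure on $T$ has a barycenter, the point minimizing the mean square distance. The barycenter commutes with isometries and is $1$-Lipschitz for the $L^1$-Wasserstein distance~\cite[Theorem 6.3]{Sturm}. So the pointwise barycenter $u$ of sections $u_1,\dots,u_n$, taken with equal weights, satisfies
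\begin{equation}\label{convex}
D_u\le\tfrac1n(D_{u_1}+\dots+D_{u_n})\quad\text{almost everywhere.}
\end{equation}

Admissible sections exist. Indeed, cover $X$ by finitely many discs, each containing at most one puncture, so that each puncture lies in the closure of only one disc. By our hypothesis, $\cT$ has a flat section over the part of each disc lying in $X^\circ$. Their barycenter, weighted by a smooth partition of unity, is locally Lipschitz and is flat near the punctures.

Let $E_0$ be the infimum of $E$ on admissible sections. Applying \eqref{convex} to two sections gives
$$E_0\le\tfrac12E(u)+\tfrac12E(v)-\tfrac14\|D_u-D_v\|_2^2.$$
Together with \eqref{fourier}, this shows that for a minimizing sequence $(u_n)$ the differentials $\phi(u_n)$ converge in $L^1$, to a limit which does not depend on the sequence. We call this limit $\phi(\cT)$. It satisfies $2\|\phi(\cT)\|_1=E_0$, and (1) is clear from the construction.

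We check that $\phi(\cT)$ is rational. Let $\eta$ be a smooth function with compact support in a coordinate disc of $X^\circ$, and let $h_s(z)=z+s\eta(z)$ for small real $s$. If $u$ is admissible, then so is $u\circ h_s^{-1}$, and a change of variables gives
$$E(u\circ h_s^{-1})=E(u)-4s\operatorname{Re}\int u_z^2\,\eta_{\bar z}\,dA+O(s^2E(u)),$$
where $dA$ is Lebesgue measure and the implied constant depends only on $\eta$. The left side is at least $E_0$. Take $u=u_n$, let $n\to\infty$, and then let $s\to0$ from both sides. Doing the same for $i\eta$, we find that the coefficient of $\phi(\cT)$ is a weak solution of the Cauchy--Riemann equation. By Weyl's lemma, $\phi(\cT)$ is holomorphic on $X^\circ$. Being integrable, it has at most simple poles at the punctures.

For (2), let $d=\deg f$. Pulling back a section multiplies its energy by $d$. Conversely, let $v$ be an admissible section of $f^*\cT$. For all but finitely many $p\in X^\circ$, the values of $v$ on $f^{-1}(p)$ are $d$ points of the fiber $\cT_p$. Their barycenter defines a section $u$ of $\cT$, and $E(u)\le E(v)/d$ by \eqref{convex} and the Cauchy--Schwarz inequality. Hence the pullback of a minimizing sequence is minimizing, which proves (2).

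For (3), suppose that $\gamma$ moves every point of $T$ by at least $\ell>0$. Choose an immersion $c:\RR/\ZZ\times[0,1]\to X^\circ$ such that the loops $c(\cdot,s)$ are freely homotopic to $\gamma$. An admissible $u$ is defined along all but finitely many of these loops, and its length along each is at least $\ell$. Integrating in $s$ and applying the Cauchy--Schwarz inequality gives $\ell^2\le CE(u)$, where $C$ depends only on $c$. So $E_0>0$.
\end{proof}

\section{Arithmeticity and the monodromy}\label{monosect}

We again assume, until Theorem~\ref{arith}, that $P$ is not Liouvillian and that $N(X,P)$ is infinite.

Fix a nonconstant $x\in\CC(X)$ and a finite set $\Sigma$ containing the poles of $P$ and the zeros and poles of $dx$. On $X^\circ=X\smallsetminus\Sigma$, equation \eqref{linear} has a monodromy representation
$$\rho:\pi_1(X^\circ)\to\SL_2(\CC),$$
whose projectivization is the monodromy of a developing map $\tau$. Replacing $x$ by $z$ multiplies the solutions of \eqref{linear} by $(dz/dx)^{1/2}$. So Proposition~\ref{regular} shows that all singularities of \eqref{linear} are regular, and that for some $n$ the $n$-th power of each local monodromy is unipotent. Adjoin to $\CC(X)$ an $n$-th root of a function with a simple zero at each point of $\Sigma$, and replace $X$ by the resulting cover and $\Sigma$ by a finite set containing its preimage and the ramification points. By Lemma~\ref{index}(1) our hypotheses persist. We now have the following properties.
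\begin{enumerate}
\item[(a)] The local monodromies of $\rho$ are unipotent.
\item[(b)] The image of $\rho$ is Zariski dense in $\SL_2(\CC)$.
\item[(c)] Every correspondence has a cover $(Z,f_1,f_2)$ on a Zariski open subset of which $f_1^*\rho$ and $f_2^*\rho$ are isomorphic.
\end{enumerate}
Property (b) is Schlesinger's theorem. For (c), adjoin a square root of $d(x\circ f_2)/d(x\circ f_1)$. From now on we test invariance only on correspondences as in (c). For $\sigma\in\Aut(\CC)$, the representation $\rho^\sigma=\sigma\circ\rho$ also satisfies (a), (b) and (c).

\subsection{The infinite places}

\begin{prop}\label{infinite}
Let $\sigma\in\Aut(\CC)$ and suppose that $\rho^\sigma$ is not conjugate into $\SU(2)$. Then the projectivizations of $\rho^\sigma$ and $\rho$ are conjugate, and there is an invariant angle function $w\ge0$ with $\kappa(w)>0$.
\end{prop}

\begin{proof}
Let $(\cE,\nabla)$ be Deligne's canonical extension of the flat bundle of $\rho^\sigma$~\cite{Deligne}. This is the unique extension to a vector bundle on $X$ on which the connection has logarithmic poles along $\Sigma$ and nilpotent residues. Its determinant is the trivial flat line bundle. The construction is functorial, and it commutes with pullback because residues are only multiplied by ramification indices. So on each correspondence (c) gives an isomorphism
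$$\iota:f_1^*(\cE,\nabla)\to f_2^*(\cE,\nabla).$$
For a line subbundle $\cL\subseteq\cE$, the connection induces a rational $\cO_X$-linear map
$$\beta_\cL:\cL\to(\cE/\cL)\otimes K_X$$
with at most simple poles. It is nonzero because $\rho^\sigma$ is irreducible.

We first show that $\cE$ is not polystable. If it were, then by the theorem of Narasimhan and Seshadri~\cite{NS} it would carry a holomorphic connection $\nabla_0$ with unitary monodromy. Holomorphic sections of a flat unitary bundle on a compact curve are flat. It follows that $\iota$ carries $f_1^*\nabla_0$ to $f_2^*\nabla_0$, and that $\nabla_0$ induces the trivial connection on $\det\cE$. Thus $\Phi=\nabla-\nabla_0$ is a trace-free rational section of $\operatorname{End}(\cE)\otimes K_X$ which is respected by every $\iota$. It is nonzero, as $\rho^\sigma$ is not unitary. Its determinant is an invariant quadratic differential, so $\Phi$ is nilpotent by Lemma~\ref{noinv}. If $\cL$ is its kernel, then $\Phi$ induces a nonzero rational map $\cE/\cL\to\cL\otimes K_X$. Composing this map with $\beta_\cL$ gives a nonzero invariant quadratic differential, which is impossible.

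Therefore there is an exact sequence
$$0\to\cL\to\cE\to\cL^{-1}\to0$$
with $\deg\cL\ge0$, which does not split if $\deg\cL=0$. For any map $f:Z\to X$, the only line subbundle of $f^*\cE$ of nonnegative degree is $f^*\cL$. Indeed, another one would map nontrivially to $f^*\cL^{-1}$, which forces $\deg\cL=0$ and splits the pulled back sequence. But $f^*$ is injective on $H^1(X,\cL^2)$, since $\cO_X$ is a direct summand of $f_*\cO_Z$. We conclude that $\iota(f_1^*\cL)=f_2^*\cL$ on every correspondence.

In a local flat frame, $\cL$ is a nonconstant map $\tau_\cL$ to $\PP^1$, whose monodromy is the projectivization of $\rho^\sigma$. A nonzero rational section of $\cL$ is a cyclic vector for $\nabla$. Its two coordinates therefore satisfy a second order linear equation over $\CC(X)$, and their ratio $\tau_\cL$ has rational Schwarzian. The resulting projective connection is invariant, so it is $P$ by Lemma~\ref{noinv}. This proves the first assertion.

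Finally, regard $\beta_\cL$ as a rational section of $\cL^{-2}\otimes K_X$ and put $w(p)=1+\ord_p\beta_\cL$. This is a nonnegative angle function. It is invariant, because one plus the order of a differential is multiplied by the ramification index under pullback. We have $\kappa(w)=2\deg\cL\ge0$, and Lemma~\ref{angles}(1) excludes equality.
\end{proof}

\subsection{The finite places}

\begin{prop}\label{finite}
The traces of $\rho$ are algebraic integers, and they lie in a number field.
\end{prop}

\begin{proof}
If some trace $s$ were transcendental, we could choose $\sigma$ with $\sigma(s)\notin\RR\cup\{\pm s\}$. Then $\rho^\sigma$ would be neither unitary nor projectively conjugate to $\rho$, contradicting Proposition~\ref{infinite}. So the traces are algebraic. An irreducible representation is determined by its traces and $\pi_1(X^\circ)$ is finitely generated. By the Nullstellensatz, we may therefore conjugate $\rho$ into $\SL_2(k)$ for a number field $k$. The isomorphisms in (c) are invertible solutions of linear systems over $k$, so they may be taken over $k$ as well.

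Let $v$ be a finite place of $k$ and let $T$ be the Bruhat--Tits tree, on which $\operatorname{GL}_2(k_v)$ acts. An element of $\SL_2(k_v)$ fixes a point if its trace is integral, and has positive translation length otherwise~\cite[Chapter II]{Serre}. By (a), Proposition~\ref{tree} applies to the flat bundle $\cT$ defined by $\rho$. By (c) and parts (1) and (2) of that proposition, $\phi(\cT)$ is invariant. So it vanishes by Lemma~\ref{noinv}, and part (3) shows that all traces are integral at $v$.
\end{proof}

\subsection{The arithmeticity theorem}

\begin{thm}\label{arith}
Let $P_0$ be a non-Liouvillian projective connection on a curve $X_0$. Then $N(X_0,P_0)$ is infinite if and only if $P_0$ is arithmetic. In that case the monodromy group $\Gamma_0$ of a suitable developing map is an arithmetic lattice in $\PSL_2(\RR)$, and $P_0$ is a pullback of $P_{\Gamma_0}$.
\end{thm}

\begin{proof}
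One implication is Lemma~\ref{index}(3). Suppose that $N(X_0,P_0)$ is infinite, and let $X\to X_0$, $P$ and $\rho$ be the cover, connection and representation constructed above.

Some $\rho^\sigma$ is not unitary. Otherwise, by Proposition~\ref{finite}, the traces would be integers of a fixed number field with all conjugates in $[-2,2]$. They would take only finitely many values, contradicting (b). So Proposition~\ref{infinite} and Lemma~\ref{angles}(2) apply. After shrinking $X^\circ$ and conjugating, we may assume that $\tau$ maps the universal cover of $X^\circ$ into $\fh$ and that $\rho$ takes values in $\SL_2(\RR)$.

Let $\Delta$ be the group generated by the squares in the image of $\rho$. It has finite index in that image, so it is Zariski dense. Let $F\subseteq\RR$ be the number field generated by its traces. Suppose that $\sigma\in\Aut(\CC)$ is not the identity on $F$. If $\rho^\sigma$ were projectively conjugate to $\rho$, then the two would differ, up to conjugation, by a character with values $\pm1$, and $\sigma$ would fix the traces of $\Delta$. So $\rho^\sigma$ is unitary by Proposition~\ref{infinite}. In particular, $F$ is totally real.

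Let $B$ and $\mathfrak O$ be the spans of $\Delta$ in $M_2(\RR)$ over $F$ and over its ring of integers $\cO_F$. Choose a basis $\delta_1,\dots,\delta_4$ of $M_2(\RR)$ in $\Delta$. The dual basis for the trace form lies in the $F$-span of the $\delta_i$. Since $\tr(\delta\delta_i)\in\cO_F$ for all $\delta\in\Delta$, the ring $\mathfrak O$ lies in the $\cO_F$-span of the dual basis. Hence $B$ is a quaternion algebra over $F$, split at the identity embedding, and $\mathfrak O$ is an order in $B$. At any other embedding $\sigma$, the algebra $B\otimes_{F,\sigma}\RR$ is the real span of $\sigma(\Delta)$. As $\sigma(\Delta)$ is conjugate into $\SU(2)$, this is Hamilton's algebra. So the norm one group of $\mathfrak O$, which contains $\Delta$, projects to an arithmetic lattice. Let $\Lambda$ be a torsion-free subgroup of finite index in that lattice.

Shrinking further if necessary, we find a Zariski open set $X_0^\circ\subseteq X_0$ and a finite unramified cover $Y^\circ\to X_0^\circ$, factoring through $X^\circ$, on which the monodromy group $\Lambda'$ of $\tau$ is contained in $\Lambda$. Then $\tau$ induces a nonconstant holomorphic map $Y^\circ\to\Lambda\backslash\fh$. By the big Picard theorem it is a morphism of algebraic curves. Therefore $\Lambda'$, the image of the fundamental group, has finite index in $\Lambda$. The lift $Y^\circ\to\Lambda'\backslash\fh$ is algebraic for the same reason, so the image of $\tau$ is dense in $\fh$.

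The monodromy group $\Gamma_0\le\PSL_2(\CC)$ of $\tau$ on $X_0^\circ$ preserves this image, and hence lies in $\PSL_2(\RR)$. It contains $\Lambda'$ with finite index, so it is an arithmetic lattice. The holomorphic map $X_0^\circ\to\Gamma_0\backslash\fh$ induced by $\tau$ becomes algebraic on $Y^\circ$, so it extends to a map $f:X_0\to X_{\Gamma_0}$. By construction, $P_0=f^*P_{\Gamma_0}$.
\end{proof}

\begin{rem}
If a lattice $\Gamma\le\PSL_2(\RR)$ has infinite index in its commensurator, then $N(X_\Gamma,P_\Gamma)$ is infinite, as in the proof of Lemma~\ref{index}(3). So Theorem~\ref{arith} contains Margulis's criterion for $\PSL_2(\RR)$.
\end{rem}

\section{Categoricity and the Schwarzian equation}\label{catsect}

We work in a saturated differentially closed field $(\UU,\partial)$ whose constant field is $\CC$. For $R\in\CC(y)$ and $a\in\UU$, put
$$\cX_{R,a}=\{y\in\UU: y'\ne0\text{ and }\chi_R(y)=a\}.$$
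A strongly minimal set defined over a finite set of parameters is $\aleph_0$-categorical if each of its finite subsets has finite algebraic closure in it. This property, like triviality, does not depend on the choice of the parameters (see~\cite[Section 2]{NP}).

We shall use the following theorem of Casale, Freitag and Nagloo~\cite[Theorem 3.2 and Proposition 5.8]{CFN}. Its last assertion is recorded in this generality in~\cite[Section 3]{BCFN1}. Their hypothesis, that $du/dy+u^2+R/2=0$ has no algebraic solution, becomes ours on putting $A=-2u$.

\begin{thm}\label{known}
If $R$ is not Liouvillian, then $\cX_{R,0}$ is strongly minimal and has trivial forking geometry. If $y,z\in\cX_{R,0}$ and $y,y',y'',z,z',z''$ are algebraically dependent over $\CC$, then $y$ and $z$ are algebraically dependent over $\CC$.
\end{thm}

\begin{thm}\label{main}
Let $R\in\CC(y)$ and $a\in\UU$. Exactly one of the following holds.
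\begin{enumerate}
\item The function $R$ is Liouvillian, and $\cX_{R,a}$ is not strongly minimal.
\item There are an arithmetic lattice $\Gamma$ of genus zero and a nonconstant $f\in\CC(y)$ with
$$R=S_y(f)+R_\Gamma(f)\,(df/dy)^2,$$
that is, with $\chi_R(y)=\chi_{R_\Gamma}(f(y))$. The set $\cX_{R,a}$ is strongly minimal and trivial, and is not $\aleph_0$-categorical.
\item The set $\cX_{R,a}$ is strongly minimal, trivial and $\aleph_0$-categorical.
\end{enumerate}
Moreover, for each $y\in\cX_{R,a}$ the set $\cX_{R,a}\cap\CC(y)^{\rm alg}$ has $N(R)$ elements.
\end{thm}

\begin{proof}
We reduce to $a=0$ by a change of derivation, as in~\cite{FS}. Choose $u\in\UU$ with $u'\ne0$ and $S(u)=a$, and let $\delta=(1/u')\partial$. Then $(\UU,\delta)$ is differentially closed, with the same constants and the same sets definable with parameters. By the chain rule,
$$\chi_R(y)=(u')^2\chi_{R,\delta}(y)+a,$$
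where $\chi_{R,\delta}$ is computed with $\delta$. So $\cX_{R,a}$ is the fiber over zero for $\delta$, and we may assume that $a=0$. Write $\cX=\cX_{R,0}$.

For $y\in\cX$ and nonconstant $z\in\CC(y)^{\rm alg}$, the chain rule gives
$$\chi_R(z)=(y')^2\bigl(S_y(z)+R(z)(dz/dy)^2-R(y)\bigr).$$
Comparison with \eqref{selfcorr} proves the last assertion.

If $R=dA/dy-A^2/2$ with $A$ algebraic, then the nonconstant solutions of $y''+A(y)(y')^2=0$ lie in $\cX$. So $\cX$ has an infinite definable subset of order two, and is not strongly minimal.

Suppose that $R$ is not Liouvillian, so that Theorem~\ref{known} applies. Let $k\subseteq\CC$ be generated by the coefficients of $R$. No element of $\cX$ is algebraic over $k$. We claim that for $y\in\cX$,
$$\cX\cap\acl(k,y)=\cX\cap\CC(y)^{\rm alg}.$$
The left side is contained in the right by Theorem~\ref{known}. An element $z$ of the right side is algebraic over $k,y$ and finitely many constants. By strong minimality, $z$ generates an extension of transcendence degree $0$ or $3$ of any differential field containing $k$. So the constants can be removed one at a time, and the claim follows.

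By triviality, the algebraic closure in $\cX$ of a finite subset is the union of the closures of its elements. Hence $\cX$ is $\aleph_0$-categorical if and only if $N(R)$ is finite. By Theorem~\ref{arith}, this fails if and only if $R=f^*P_\Gamma$ with $\Gamma$ arithmetic. Here $X_\Gamma$ is dominated by $\PP^1$, so it has genus zero, and \eqref{rule} gives the formula in (2). Conversely, any $R$ of that form is non-Liouvillian by Lemma~\ref{index}(3).
\end{proof}

\section{Effective finiteness results}

We now bound $N(X,P)$ when it is finite. Call $p\in X$ a \emph{cone point of order $n\ge1$} if it is regular, $\theta(p)=\pm1/n$, and the local monodromy of a developing map is finite. Equivalently, $z^{1/n}$ is a developing map for some local coordinate $z$ at $p$. The cone points of order one are the points where $P$ has no pole. Put
$$\nu(p)=\begin{cases}1-1/n&\text{if $p$ is a cone point of order $n$,}\\ 1&\text{if $p$ is any other regular point,}\\ m(p)/2&\text{if $p$ is irregular,}\end{cases}$$
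and define
$$\vol(X,P)=2g_X-2+\sum_{p\in X}\nu(p).$$
For a lattice $\Gamma$, the number $\vol(X_\Gamma,P_\Gamma)$ is the area of $\Gamma\backslash\fh$ divided by $2\pi$, and it is at least $1/42$.

\begin{lem}\label{volume}
For any map $f:Y\to X$ we have $\vol(Y,f^*P)\ge\deg f\cdot\vol(X,P)$. For $R\in\CC(y)$ we have $\vol(\PP^1,R)\le\deg R$.
\end{lem}

\begin{proof}
By the Riemann--Hurwitz formula, it suffices for the first assertion to show that $1-\nu(\tilde p)\le e(1-\nu(p))$ whenever $\tilde p$ lies over $p$ with ramification index $e$. If $\tilde p$ is irregular, equality holds by \eqref{local}. If $\tilde p$ is a cone point of order $n$, then $p$ is a cone point of order $en$, and equality holds again. In the remaining case the left side is zero and the right side is nonnegative.

The second assertion is clear for $R=0$. Otherwise let $r_1$ and $r_2$ be the degrees of the numerator and denominator of $R$, so that $\deg R=\max(r_1,r_2)$. The finite poles contribute at most $r_2$ to $\sum\nu(p)$. The order of the pole at infinity is $r_1-r_2+4$, so that point contributes at most $\max(1,2+(r_1-r_2)/2)$. Hence the volume is at most $\max(r_2-1,(r_1+r_2)/2)$.
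\end{proof}

The constant in the next theorem comes from the $(2,3,13)$ triangle group, as it does in Belolipetsky's bound for automorphism groups of non-arithmetic Riemann surfaces~\cite{Bel}.

\begin{thm}\label{bound}
If $P$ is neither Liouvillian nor arithmetic, then
$$N(X,P)\le\tfrac{78}{7}\vol(X,P),$$
and the constant is best possible. In particular, in case (3) of Theorem~\ref{main} we have $N(R)\le\frac{78}{7}\deg R$.
\end{thm}

\begin{proof}
By Theorem~\ref{arith} and Lemma~\ref{index}(2), we have $P=f^*P_0$ with $\deg f=N(X,P)$. The connection $P_0$ on $X_0$ is again neither Liouvillian nor arithmetic. By Lemma~\ref{volume}, it is enough to show that $\vol(X_0,P_0)\ge7/78$. Suppose not.

Assume first that $P_0$ has an irregular point. That point contributes at least $3/2$, and every other pole contributes at least $1/2$. So $X_0=\PP^1$, and either there is a single pole, of order at most four, or the poles are one of order three and a cone point of order two. The double cover branched at the two poles reduces the second case to the first. In the first case, put the pole at $y=\infty$. Then $(P_0)_y$ is a polynomial, and the bound on the order of the pole makes it constant. So $P_0$ is Liouvillian, a contradiction.

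Thus all points are regular, and the monodromy group is Zariski dense. Consider the orbifold obtained from $X_0$ by giving each cone point its order and deleting the other poles. Its Euler characteristic is $-\vol(X_0,P_0)$, and its fundamental group surjects onto the projective monodromy group. An orbifold of nonnegative Euler characteristic has virtually abelian fundamental group, so the volume is positive. A positive volume below $1/6$ occurs only for a sphere with three cone points and no punctures. The inequality
$$0<1-\frac1{n_1}-\frac1{n_2}-\frac1{n_3}<\frac7{78}$$
leaves the orders
$$(2,3,n)\ \text{ for }7\le n\le12,\qquad(2,4,5),\qquad(2,4,6),\qquad(3,3,4).$$
A projective connection on $\PP^1$ with three regular poles is determined by their positions and the values of $\theta$. So $P_0$ is the uniformizing connection of one of these triangle groups. All of them are arithmetic, by Takeuchi's list~\cite{Tak77}, and this is a contradiction.

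The $(2,3,13)$ group is not on that list, and it has volume $7/78$. A subgroup of index $d$ has volume $7d/78$, and it has $N\ge d$ by Lemma~\ref{index}(1). So equality holds for all of these subgroups.
\end{proof}

\begin{corr}\label{constructible}
Fix $r$. The functions $R$ of degree at most $r$ for which $\cX_{R,0}$ is strongly minimal and not $\aleph_0$-categorical form a constructible subset of the space of rational functions of degree at most $r$.
\end{corr}

\begin{proof}
By Theorem~\ref{main}, these are the functions $f^*R_\Gamma$ of degree at most $r$ with $\Gamma$ arithmetic of genus zero. Lemma~\ref{volume} gives $\deg f\cdot\vol(X_\Gamma,P_\Gamma)\le r$. So $\deg f\le42r$, and the covolume of $\Gamma$ is bounded. By Borel's theorem~\cite{Borel}, there are only finitely many conjugacy classes of arithmetic lattices of bounded covolume. For each of them, the pullbacks by maps of bounded degree form a constructible set by Chevalley's theorem.
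\end{proof}

For $\alpha,\beta,\gamma\in\CC$, the hypergeometric connection with $\theta=\alpha,\beta,\gamma$ at $0,1,\infty$ is
$$R_{\alpha,\beta,\gamma}(y)=\frac12\left(\frac{1-\alpha^2}{y^2}+\frac{1-\beta^2}{(y-1)^2}+\frac{\alpha^2+\beta^2-\gamma^2-1}{y(y-1)}\right).$$

\begin{corr}
There are only finitely many $(\alpha,\beta,\gamma)\in\CC^3$ for which the Schwarzian equation of $R_{\alpha,\beta,\gamma}$ is strongly minimal and not $\aleph_0$-categorical. For every other strongly minimal equation in this family, $N(R_{\alpha,\beta,\gamma})\le11$.
\end{corr}

\begin{proof}
The volume is at most $1$, so the second assertion follows from Theorem~\ref{bound}. For the first, write $R_{\alpha,\beta,\gamma}=f^*R_\Gamma$. As in the previous proof, $\deg f\le42$ and there are finitely many possibilities for $\Gamma$. By \eqref{local}, each of $\alpha,\beta,\gamma$ is zero or has the form $\pm e/n$, where $e\le42$ and $n$ is the order of the stabilizer in $\Gamma$ of a point of $\fh$.
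\end{proof}

We close with two examples which show that Theorem~\ref{main} can be stated neither in terms of uniformizing equations alone nor in terms of the monodromy alone.

\begin{exam}
Pull back the connection of the arithmetic $(2,3,7)$ triangle group by the double cover branched at the cone points of orders $2$ and $7$. The result is $R_{1/3,1/3,2/7}$. Its equation is not $\aleph_0$-categorical. It is not the uniformizing equation of any lattice, since $2/7$ is not the reciprocal of an integer.
\end{exam}

\begin{exam}\label{modularmono}
The connection $R_{1/3,1/2,0}$ is that of $j/1728$, and it comes from the Gauss equation with parameters $(\frac1{12},\frac1{12};\frac23)$. The connection $R=R_{1/3,1/2,2}$ comes from the parameters $(\frac{13}{12},-\frac{11}{12};\frac23)$. These Gauss equations are irreducible and their parameters differ by integers, so they have isomorphic monodromy. Thus $R$ has projective monodromy group $\PSL_2(\ZZ)$, and in particular is not Liouvillian.

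For an arithmetic connection $f^*P_\Gamma$ we have $\kappa(|\theta|)=\deg f\cdot\vol(X_\Gamma,P_\Gamma)>0$. Here $\kappa(|\theta|)=1-\frac13-\frac12-2<0$, so $R$ is not arithmetic. Its volume is $1/6$, so Theorem~\ref{bound} gives $N(R)\le13/7$, that is, $N(R)=1$. Therefore any $n$ distinct elements of $\cX_{R,0}$, together with their first two derivatives, generate a field of transcendence degree $3n$ over $\CC$.
\end{exam}

\end{document}
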